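\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}
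\DeclareMathOperator{\mult}{mult}

\title{Effective base point freeness on Frobenius split varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a Frobenius split projective variety $X$ of dimension $n$. We prove that $mL$ is very ample once $m$ exceeds an explicit function of $n$. The bound does not depend on the characteristic, the singularities of $X$ or the degree of $L$. If $X$ is Gorenstein, the same holds for $K_X+mL$. Thus both parts of Fujita's conjecture hold for smooth Frobenius split varieties, up to the value of the constants. More generally, we prove a positive characteristic version of Koll\'ar's effective base point freeness theorem for ample divisors on sharply $F$-pure pairs of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Fujita's conjecture} \cite{Fuj87} predicts that for an ample line bundle $L$ on a smooth projective variety $X$ of dimension $n$, the adjoint bundle $K_X+mL$ is globally generated for $m\geq n+1$ and very ample for $m\geq n+2$. Before asking for the best constants, one can ask for any bound that depends only on $n$. Over the complex numbers, such bounds were found for the global generation of $K_X+mL$ in \cite{AS95}, and for the very ampleness of $2K_X+mL$ in \cite{Dem93} and \cite{Siu96}. For singular complex varieties there is Koll\'ar's \emph{effective base point freeness} theorem \cite{Kol93}: if $(X,\Delta)$ is klt, $L$ is a nef Cartier divisor and $aL-(K_X+\Delta)$ is nef and big, then a multiple of $L$ depending only on $n$ and $a$ is globally generated.

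In positive characteristic, even the weak form of Fujita's conjecture is false. For every $m$, Gu, Zhang and Zhang \cite{GZZ22} constructed a smooth polarized surface on which $K_X+mL$ has a base point. The \emph{Frobenius split} varieties of Mehta and Ramanathan \cite{MR85} (Definition~\ref{dfn:split}) are much better behaved. They include toric varieties, Schubert varieties, ordinary abelian varieties and all globally $F$-regular varieties, and their ample line bundles have no higher cohomology. However, the complex proofs apply vanishing theorems on a log resolution, and a blow-up of a Frobenius split variety need not be Frobenius split. This leaves the following question: \emph{Is there a multiple, depending only on the dimension, that makes every ample line bundle on a Frobenius split variety very ample?} We show that there is. Set
\[
N_n:=\binom{4n^3}{n}.
\]

\begin{thm}\label{thm:intro-split}
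Let $X$ be a Frobenius split projective scheme of dimension $n\geq1$ over an algebraically closed field, and let $L$ be an ample line bundle on $X$. Then:
\begin{enumerate}
\item \textup{(Corollary~\ref{cor:split})} The line bundle $mL$ is globally generated for $m\geq N_n$ and very ample for $m>(n+1)N_n$.
\item \textup{(Corollary~\ref{cor:split})} If $X$ is Gorenstein, for instance smooth, then $K_X+mL$ is globally generated for $m>nN_n$ and very ample for $m>(n+1)N_n$.
\item \textup{(Corollary~\ref{cor:ring})} The section ring of $L$ is generated in degrees at most $(n+1)N_n$.
\end{enumerate}
\end{thm}

The scheme $X$ need not be normal, irreducible or Cohen--Macaulay. In fact, the proof only needs local splittings, together with an upper bound for the canonical class. This gives an analog of Koll\'ar's theorem.

\begin{thm}\label{thm:intro-pairs}
Let $(X,\Delta)$ be a sharply $F$-pure projective pair of dimension $n\geq 1$ over an algebraically closed field, with $K_X+\Delta$ a $\QQ$-Cartier divisor. Let $L$ be an ample Cartier divisor.
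\begin{enumerate}
\item \textup{(Theorem~\ref{thm:ample})} Suppose that $aL-(K_X+\Delta)$ is nef for an integer $a\geq0$, and put $b=\max\{N_n,2a+2\}$. Then $mL$ is globally generated for $m\geq b$ and very ample for $m>(n+1)b+a$.
\item \textup{(Theorem~\ref{thm:adjoint})} Suppose that $r(K_X+\Delta)$ is Cartier for an integer $r\geq2$. Then for $m\geq r(N_n+2)$, the divisor $r(K_X+\Delta)+mL$ is globally generated, and $n+2$ times this divisor is very ample.
\end{enumerate}
\end{thm}

The closest earlier results in arbitrary dimension assume some positivity of $L$ beyond ampleness. Smith \cite{Smi97} and Keeler \cite{Kee08} obtained Fujita's bounds when $L$ is already globally generated, and Schwede \cite{Sch14} treated $F$-singular pairs under the same assumption. Musta\c t\u a and Schwede \cite{MS14} assume a lower bound for the Seshadri constant of $L$. Non-effective base point freeness theorems in all dimensions are proved in \cite{CTX15}, and bounds for Fano varieties in terms of the $F$-signature are the subject of \cite{Fsig26}. For surfaces, effective results were obtained in \cite{SB91} and \cite{DCF15}, and Witaszek \cite{Wit17} proved effective very ampleness for $F$-pure surfaces.

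We do not obtain the constants predicted by Fujita: the number $N_n$ grows like $n^{2n+o(n)}$. Also, unlike Koll\'ar, we require $L$ to be ample rather than nef.

Both theorems come from a local criterion (Theorem~\ref{thm:local}). It says, roughly, that if $A$ is globally generated and has large degree on all subvarieties, then a little more than half of $A$ is still globally generated. In Section~\ref{sec:ideals} we construct a substitute for the powers of the maximal ideal at a singular point. In Section~\ref{sec:local} we prove the criterion, after an outline in Section~\ref{sec:sketch} that also records the origin of the ideas we use. The two theorems are deduced in Section~\ref{sec:global}, and applications to section rings and boundedness are given in Section~\ref{sec:applications}.

\medskip
We work over an algebraically closed field $k$ of characteristic $p>0$. Unless stated otherwise, $X$ is a reduced projective $k$-scheme of dimension $n\geq1$. Varieties and subvarieties are integral. Line bundles are written additively, and a $\QQ$-line bundle is an element of $\Pic(X)\otimes\QQ$.

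\section{Preliminaries}\label{sec:prelim}

\subsection{Frobenius splittings}
We write $F^e\colon X\to X$ for the $e$-th iterate of the absolute Frobenius morphism.

\begin{dfn}[Frobenius splitting]\label{dfn:split}
The scheme $X$ is \emph{Frobenius split} if $\cO_X\to F_*\cO_X$ splits as a map of $\cO_X$-modules. It is \emph{$F$-pure} if this map splits on every stalk. Either condition forces a scheme to be reduced.
\end{dfn}

\begin{dfn}[Sharp $F$-purity \cite{Sch08}]
A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\QQ$-divisor. It is \emph{sharply $F$-pure} if for every $x\in X$ there is an $e\geq1$ such that
\[
\cO_{X,x}\longrightarrow F^e_*\cO_X(\lceil(p^e-1)\Delta\rceil)_x
\]
splits. By composing splittings, the same then holds for every multiple of $e$.
\end{dfn}

\begin{notation}\label{not:phi}
Let $M$ be a line bundle and $\varphi\colon F^e_*M\to\cO_X$ an $\cO_X$-linear map, with $e\geq 1$. Put $q=p^e$. The \emph{class} of $\varphi$ is the $\QQ$-line bundle
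\[
B=B_\varphi:=-\frac{1}{q-1}M.
\]
The letter $Q$ will always denote a power $q^j$ with $j\geq1$, and we abbreviate $F^{ej}$ to $F_Q$. For a line bundle $P$, we define the line bundle
\[
P_Q:=QP+\frac{Q-1}{q-1}M,\qquad\text{so that } P_Q=B+Q(P-B)\text{ in }\Pic(X)\otimes\QQ.
\]
Twisting $\varphi$ by $P$ gives a map $F^e_*(qP+M)\to P$. Composing $j$ maps of this kind, we obtain
\[
\varphi_Q\colon F_{Q*}P_Q\longrightarrow P.
\]
This map is surjective at every point where $\varphi$ is surjective. The set of such points is open.
\end{notation}

\subsection{$F$-pure classes}
The next definition lets us treat the settings of Theorems~\ref{thm:intro-split} and~\ref{thm:intro-pairs} together.

\begin{dfn}[$F$-pure class]
A $\QQ$-line bundle $D$ on $X$ is an \emph{$F$-pure class} if the following holds. For every closed point $x\in X$ and every ample $\QQ$-line bundle $H$, there is a map $\varphi$ as in Notation~\ref{not:phi} which is surjective at $x$ and for which $D+H-B_\varphi$ is nef.
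\end{dfn}

\begin{lem}\label{lem:classes}
\leavevmode
\begin{enumerate}
\item If $X$ is Frobenius split, then $0$ is an $F$-pure class.
\item If $X$ is Gorenstein and $F$-pure, then $K_X$ is an $F$-pure class.
\item If $(X,\Delta)$ is sharply $F$-pure and $K_X+\Delta$ is $\QQ$-Cartier, then $K_X+\Delta$ is an $F$-pure class.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), take $\varphi$ to be a splitting. For (b), the trace map $F_*\omega_X\to\omega_X$ is dual to a locally split injection, so it is surjective. Its twist by $\omega_X^{-1}$ has class $K_X$.

For (c), fix $x$ and $H$. Choose $u\geq1$ such that $u\Delta$ is integral and both $u(K_X+\Delta)$ and $uH$ are Cartier. For $q=p^e$, write $q-1=uv+w$ with $0\leq w<u$, and put $M=-uv(K_X+\Delta+H)$. Duality for the Frobenius morphism (see \cite[Section~4.1]{SS10}) gives an isomorphism of $F^e_*\cO_X$-modules
\[
\mathcal{H}om\big(F^e_*\cO_X(M+\lceil(q-1)\Delta\rceil),\cO_X\big)\cong F^e_*\cO_X\big(uvH-wK_X-\lceil w\Delta\rceil\big).
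\]
Since $w$ takes finitely many values, $\cO_X(uvH-wK_X-\lceil w\Delta\rceil)$ is globally generated for $e\gg0$. Take such an $e$ for which a splitting at $x$ exists. After trivializing $M$ at $x$, this splitting has the form $g\mapsto\sum_i\varphi_i(r_ig)$, with $r_i\in\cO_{X,x}$ and globally defined maps $\varphi_i$. Some $\varphi_i(r_i)$ is a unit, so the restriction $\varphi$ of that $\varphi_i$ to $F^e_*M$ is surjective at $x$. Its class is $\frac{uv}{q-1}(K_X+\Delta+H)$. Hence $K_X+\Delta+2H-B_\varphi$ is ample if $e$ is large. As $H$ was arbitrary, this proves (c).
\end{proof}

\subsection{Vanishing and global generation}
We use two standard results, both valid in every characteristic.

\begin{thm}[Fujita vanishing {\cite{Fuj83}, \cite[Theorem~1.4.35]{Laz04}}]\label{thm:fujita}
Let $H$ be an ample line bundle and $\cF$ a coherent sheaf on a projective $k$-scheme. There is an $m_0$ such that $H^i(\cF\otimes(mH+T))=0$ for all $i>0$, all $m\geq m_0$ and all nef line bundles $T$.
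\end{thm}

\begin{thm}[Mumford {\cite[Theorem~1.8.3]{Laz04}}]\label{thm:mumford}
Let $\cF$ be a coherent sheaf on $\PP^d$ with $H^i(\cF(-i))=0$ for $1\leq i\leq d$. Then $\cF$ is globally generated, and $H^0(\cF)\otimes H^0(\cO(1))\to H^0(\cF(1))$ is surjective.
\end{thm}

Let $A$ be an ample and globally generated line bundle on $X$, and let $Y\subset X$ be a closed subscheme of dimension at most $d$. Then $d+1$ general sections of $A$ have no common zero on $Y$. They define a finite morphism $\pi\colon Y\to\PP^d$ with $\pi^*\cO(1)=A|_Y$. We call any such morphism an \emph{$A$-projection}. The next two lemmas are forms of the argument of Keeler \cite{Kee08} and Schwede \cite{Sch14}.

\begin{lem}\label{lem:generation}
Let $\varphi$ be a map of class $B$, and let $\pi\colon Y\to\PP^d$ be an $A$-projection. Let $\ell\geq0$ be an integer and $P$ a line bundle such that $P-B-(\ell+d)A$ is ample. Then for all $Q\gg0$ and all $0\leq\nu\leq Q$, the sheaf
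\[
\pi_*F_{Q*}\big((P_Q-\nu\ell A)|_Y\big)
\]
is generated by the restrictions to $Y$ of the sections in $H^0(X,P_Q-\nu\ell A)$.
\end{lem}

\begin{proof}
Put $P'=P-(\ell+d)A$. The line bundle $H=(q-1)P'+M$ is ample by assumption. For $0\leq i\leq d$ we have
\[
P_Q-\nu\ell A-iQA=P'+\frac{Q-1}{q-1}H+\big((Q-\nu)\ell+Q(d-i)\big)A,
\]
and the last summand is nef. Apply Theorem~\ref{thm:fujita} to $\cO_Y\otimes P'$ and $\cI_Y\otimes P'$. For $Q\gg0$, uniformly in $\nu$, we get
\[
H^i\big(Y,(P_Q-\nu\ell A-iQA)|_Y\big)=0\ \ (1\leq i\leq d),\qquad H^1\big(X,\cI_Y\otimes(P_Q-\nu\ell A)\big)=0.
\]
By the projection formula, the first vanishing is the hypothesis of Theorem~\ref{thm:mumford} for our sheaf, which is therefore globally generated. By the second, all its global sections lift to $X$.
\end{proof}

\begin{lem}\label{lem:veryample}
Let $D$ be an $F$-pure class, $A$ an ample and globally generated line bundle, and $P$ a line bundle.
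\begin{enumerate}
\item If $P-D-nA$ is ample, then $\pi_*P$ is globally generated for every $A$-projection $\pi\colon X\to\PP^n$. In particular, $P$ is globally generated.
\item If $P-D-(n+1)A$ is ample, then $P$ is very ample.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $x$ be a closed point. Since ampleness is an open condition, there is a map $\varphi$, surjective at $x$, with $P-B_\varphi-nA$ ample. The image of $\varphi_Q$ is $\fc\otimes P$ for an ideal $\fc$ that is trivial at $x$. By Lemma~\ref{lem:generation} with $Y=X$ and $\ell=0$, the sheaf $\pi_*(\fc\otimes P)$ is globally generated for $Q\gg0$. Finitely many of these ideals add up to $\cO_X$, and $\pi_*$ is exact, so $\pi_*P$ is globally generated. So is $P$, because $\pi^*\pi_*P\to P$ is surjective.

(b) Let $\xi\subset X$ be a subscheme of length at most $2$, and let $\xi'\subset\PP^n$ be its scheme-theoretic image under an $A$-projection $\pi$. By (a) applied to $P-A$, there are surjections $\cO(1)^{\oplus c}\to\pi_*P\to\pi_*(P|_\xi)$ for some $c$. The composite factors through $\cO_{\xi'}(1)^{\oplus c}$. Since $\xi'$ has length at most $2$, the map $H^0(\PP^n,\cO(1))\to H^0(\cO_{\xi'}(1))$ is surjective. Hence $H^0(X,P)\to H^0(\xi,P|_\xi)$ is surjective for every such $\xi$, which means that $P$ is very ample.
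\end{proof}

\section{Construction of the limit ideals}\label{sec:ideals}

At a smooth point, vanishing to order $t$ imposes at most $\binom{t+n-1}{n}$ linear conditions. There is no such bound at a singular point of a Frobenius split variety. For example, at the vertex of the cone over a rational normal curve of degree $r$, the square of the maximal ideal has colength $r+2$. In this section we show that a flat limit of fat points in the smooth locus has all the properties that we need. The idea of approaching a singular point by smooth points comes from \cite{AS95}.

\begin{prop}\label{prop:ideals}
Let $x\in X$ be a closed point that is not isolated, and let $(R,\fm)$ be its local ring. There are $\fm$-primary ideals $\fm=\fj_1\supset\fj_2\supset\cdots$ with the following properties.
\begin{enumerate}
\item We have $\fj_s\fj_t\subset\fj_{s+t}$ for all $s,t\geq1$.
\item We have $\dim_kR/\fj_t\leq\binom{t+n-1}{n}$.
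\item Let $Q$ be any power of $p$, and let $\theta\colon R\to R$ be an additive map with $\theta(r^Qg)=r\theta(g)$ for all $r,g\in R$. Then
\[
\theta\big(\fj_{Q(t+n-1)}\big)\subset\fj_t\qquad\text{for all }t\geq1.
\]
\end{enumerate}
\end{prop}

\begin{proof}
The smooth locus of $X$ is dense, so there is an integral curve through $x$ whose generic point lies in it. Let $(V,\fm_V)$ be the local ring of the normalization of this curve at a point over $x$, and let $K$ be its fraction field. We have a local homomorphism $\gamma\colon R\to V$. Put $S=R\otimes_kV$ and $R_K=R\otimes_kK$. These rings are Noetherian, and $S\subset R_K$. Let $I\subset S$ and $I_K\subset R_K$ be the kernels of the maps $r\otimes v\mapsto\gamma(r)v$ to $V$ and to $K$. The maximal ideal $I_K$ defines a $K$-point in the smooth locus of $X\times_kK$. Hence the localization of $R_K$ at $I_K$ is regular, of some dimension $c$ with $1\leq c\leq n$. Define
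\[
J_t=S\cap I_K^t,\qquad \fj_t=\text{the image of $J_t$ in }S/\fm_VS=R.
\]
We have $J_1=I$ and $I^t\subset J_t$, and the image of $I$ in $R$ is $\fm$. Thus $\fj_1=\fm$ and $\fm^t\subset\fj_t\subset\fm$. Part (a) follows from $J_sJ_t\subset J_{s+t}$.

The $V$-module $S/J_t$ is finitely generated, being a quotient of $S/I^t$. It is torsion-free and its generic fiber is $R_K/I_K^t$. So it is free of rank $\binom{t+c-1}{c}\leq\binom{t+n-1}{n}$. Its closed fiber is $R/\fj_t$, which proves (b).

For (c), we first note that
\begin{equation}\label{eq:pigeon}
I_K^{Q(t+n-1)}\subset (I_K^t)^{[Q]},
\end{equation}
where the right side is the ideal generated by the $Q$-th powers of the elements of $I_K^t$. That ideal is $I_K$-primary, so we may check the inclusion after localizing at $I_K$. If a monomial in $c$ regular parameters has exponents $b_1,\dots,b_c$ with sum $Q(t+n-1)$, then $\sum\lfloor b_i/Q\rfloor>t+n-1-c\geq t-1$. This gives \eqref{eq:pigeon}.

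Let $V'=V^{1/Q}$, a discrete valuation ring with residue field $k$ and fraction field $K'=K^{1/Q}$. Put $S'=R\otimes_kV'$ and $R_{K'}=R\otimes_kK'$. Define
\[
\Theta\colon R_K\longrightarrow R_{K'},\qquad \Theta(r\otimes v)=\theta(r)\otimes v^{1/Q}.
\]
This is well defined because $\theta(\lambda r)=\lambda^{1/Q}\theta(r)$ for $\lambda\in k$. It maps $S$ into $S'$, and the induced map $S/\fm_VS\to S'/\fm_{V'}S'$ is $\theta$. Moreover, $\Theta(g^Qh)=g\Theta(h)$ for all $g,h\in R_K$. By \eqref{eq:pigeon},
\[
\Theta\big(J_{Q(t+n-1)}\big)\subset S'\cap I_K^tR_{K'}=J_tS'.
\]
The equality holds because $S'/J_tS'=(S/J_t)\otimes_VV'$ is free over $V'$, and so embeds in its generic fiber $R_{K'}/I_K^tR_{K'}$. Reducing modulo $\fm_{V'}$ proves (c).
\end{proof}

We regard each $\fj_t$ as an ideal sheaf on $X$ that is trivial away from $x$. After trivializing the line bundles at $x$, part (c) applies to the maps of Notation~\ref{not:phi}. It gives
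\begin{equation}\label{eq:root}
\varphi_Q\Big(F_{Q*}\big(\fj_{Q(t+n-1)}\otimes P_Q\big)\Big)\subset\fj_t\otimes P.
\end{equation}

\section{A local criterion for base point freeness}\label{sec:local}

In this section we prove the main technical result.

\begin{thm}\label{thm:local}
Let $D$ be an $F$-pure class on $X$, and let $x\in X$ be a closed point. Let $A$ be an ample and globally generated line bundle such that $A-D$ is ample and
\begin{equation}\label{eq:degree}
A^{\dim Z}\cdot Z>N_n
\end{equation}
for every positive-dimensional subvariety $Z\subset X$ containing $x$. Then every line bundle $P$ for which $P-D-\frac12A$ is ample has a global section that does not vanish at $x$.
\end{thm}

\subsection{Informal sketch of the proof of Theorem~\ref{thm:local}}\label{sec:sketch}

\begin{itemize}
\item[Step 1:] We look for sections of a bounded multiple of $A$ that lie in $\fj_s$, for a large $s$, and have $x$ as an isolated common zero. As in Siu's work \cite{Siu96}, we remove the components of the base locus by comparing a number of sections with a fixed number of conditions at $x$.

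\item[Step 2:] Let $Z$ be a component of the zero set of the current base ideal $\fa$. We consider the largest $\nu\leq Q$ such that the image of $\fa^\nu$ under $\varphi_Q$ does not vanish on $Z$. Exponents of this kind define the $F$-thresholds of \cite{MTW05}. If $\nu=Q$, then $\varphi_Q$ produces a section which is nonzero on $Z$, and by \eqref{eq:root} the index of the limit ideal drops by at most $n-1$.

\item[Step 3:] If $\nu<Q$, then $\varphi_Q$ induces a nonzero map from a thickening of $Z$ that does not depend on $Q$. Pushing forward to a projective space, we find at least $A^{\dim Z}\cdot Z$ sections that are independent on $Z$. This is more than the number of conditions at $x$. Steps 2 and 3 make up Lemma~\ref{lem:key}.

\item[Step 4:] After $n$ rounds, $x$ is isolated in the base locus. We then lift sections from an Artinian scheme and apply $\varphi_Q$ (Lemma~\ref{lem:isolated}), in the manner of \cite{MS14} and \cite{CTX15}.
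\end{itemize}

\subsection{Proof of Theorem~\ref{thm:local}}
There is nothing to prove if $x$ is an isolated point of $X$, so we assume that it is not. Fix ideals $\fj_t$ as in Proposition~\ref{prop:ideals}. Since $D$ is an $F$-pure class and ampleness is an open condition, we can fix a map $\varphi$, surjective at $x$, whose class $B$ satisfies
\begin{equation}\label{eq:B}
A-B\ \text{ is ample},\qquad P-B-\tfrac12A\ \text{ is ample}.
\end{equation}

\begin{lem}[Key Lemma]\label{lem:key}
Let $t\geq1$ and $\ell\geq0$ be integers. Let $\fa\subset\fj_{t+n-1}$ be an ideal sheaf, possibly zero, such that $\fa\otimes\ell A$ is globally generated. Let $Z$ be an irreducible component of the zero set of $\fa$, with its reduced structure. Suppose that $x\in Z$, that $d=\dim Z\geq1$, and that
\[
A^d\cdot Z>\binom{t+n-1}{n}.
\]
Then some section in $H^0\big(X,\fj_t\otimes(\ell+n+1)A\big)$ does not vanish identically on $Z$.
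\end{lem}

\begin{proof}
Put $T=(\ell+n+1)A$, and let $\eta$ be the generic point of $Z$. Let $Y\subset X$ be the closed subscheme defined by the primary component of $\fa$ at $\eta$. Thus $Y$ is supported on $Z$, and $\cI_Y$ agrees with $\fa$ at $\eta$. Choose $A$-projections $\pi\colon Y\to\PP^d$ and $\pi'\colon X\to\PP^n$. By \eqref{eq:B}, both $T-B-(\ell+n)A$ and $T-B-(\ell+d)A$ are ample. Fix $Q$ so large that Lemma~\ref{lem:generation} applies to $T$ for both $\pi$ and $\pi'$.

Let $f_1,\dots,f_c$ be global sections generating $\fa\otimes\ell A$. For a monomial $\Pi$ of degree $\nu$ in the $f_i$, consider the $\cO_X$-linear map
\[
\psi_\Pi\colon F_{Q*}(T_Q-\nu\ell A)\longrightarrow T|_Z,\qquad g\longmapsto\varphi_Q(\Pi g)|_Z.
\]
The map $\varphi_Q$ is surjective at $x$, and hence at $\eta$. So $\psi_1\neq0$. Let $\nu$ be the largest integer with $0\leq\nu\leq Q$ such that $\psi_\Pi\neq0$ for some monomial $\Pi$ of degree $\nu$, and fix such a $\Pi$.

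\medskip
\emph{Case 1: $\nu=Q$.} By Lemma~\ref{lem:generation} for the finite morphism $\pi'$, the sheaf $F_{Q*}(T_Q-Q\ell A)$ is globally generated on $X$. Hence it has a global section $g$ with $\psi_\Pi(g)\neq0$. That is, $\varphi_Q(\Pi g)\in H^0(X,T)$ does not vanish identically on $Z$. By Proposition~\ref{prop:ideals}(a), we have $\fa^Q\subset\fj_{Q(t+n-1)}$. So $\varphi_Q(\Pi g)$ is a section of $\fj_t\otimes T$ by \eqref{eq:root}, as required.

\medskip
\emph{Case 2: $\nu<Q$.} By maximality, $\psi_{f_i\Pi}=0$ for every $i$. Hence $\psi_\Pi$ vanishes on $F_{Q*}(\fa\otimes(T_Q-\nu\ell A))$. The image of $F_{Q*}(\cI_Y\otimes(T_Q-\nu\ell A))$ under $\psi_\Pi$ is then a subsheaf of $T|_Z$ that vanishes at $\eta$. Since $Z$ is integral, this image is zero. Thus $\psi_\Pi$ factors through a surjection
\[
F_{Q*}\big((T_Q-\nu\ell A)|_Y\big)\longrightarrow\cN
\]
onto a nonzero subsheaf $\cN\subset T|_Z$. The finite morphism $\pi|_Z\colon Z\to\PP^d$ has degree $A^d\cdot Z$, so $\pi_*\cN$ has rank $A^d\cdot Z$.

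By Lemma~\ref{lem:generation} for $\pi$, the sheaf $\pi_*\cN$ is generated by the sections $\varphi_Q(\Pi g)|_Z$ with $g\in H^0(X,T_Q-\nu\ell A)$. All of them lie in the image $W$ of the restriction map $H^0(X,T)\to H^0(Z,T|_Z)$. A sheaf cannot be generated by fewer sections than its rank. Together with Proposition~\ref{prop:ideals}(b), this gives
\[
\dim_kW\geq A^d\cdot Z>\binom{t+n-1}{n}\geq\dim_k\frac{H^0(X,T)}{H^0(X,\fj_t\otimes T)}.
\]
Therefore $H^0(X,\fj_t\otimes T)$ does not map to zero in $W$.
\end{proof}

\begin{lem}\label{lem:isolated}
Let $s,\ell\geq1$ be integers. Let $\fb\subset\fj_s$ be an ideal sheaf such that $\fb\otimes\ell A$ is globally generated and $x$ is an isolated point of its zero set. If $P-B-\frac{n\ell}{s}A$ is ample, then $P$ has a global section that does not vanish at $x$.
\end{lem}

\begin{proof}
Put $c=n/s$ and $h=h(Q)=\lceil cQ\rceil$. We first show that
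\begin{equation}\label{eq:H1}
H^1(X,\fb^h\otimes P_Q)=0\qquad\text{for }Q\gg0.
\end{equation}
Let $\mu\colon\widetilde X\to X$ be the blow-up of $\fb$, and write $\fb\cO_{\widetilde X}=\cO_{\widetilde X}(-E)$. By Serre's theorems, for $h\gg0$ we have $\mu_*\cO(-hE)=\fb^h$ and $R^i\mu_*\cO(-hE)=0$ for $i>0$. So the group in \eqref{eq:H1} equals $H^1(\widetilde X,\mu^*P_Q-hE)$. The line bundle $\ell\mu^*A-E$ is globally generated and $\mu$-ample. Hence
\[
G:=\mu^*(P-B)-cE=\mu^*(P-B-c\ell A)+c(\ell\mu^*A-E)
\]
is ample. Now
\[
\mu^*P_Q-hE=QG+\mu^*B-(h-cQ)E,\qquad 0\leq h-cQ<1.
\]
For $Q\gg0$, the difference between this line bundle and any fixed ample line bundle is nef. So \eqref{eq:H1} follows from Theorem~\ref{thm:fujita}.

Fix such a $Q$. As $x$ is an isolated point of the zero set of $\fb$, \eqref{eq:H1} shows that
\[
H^0(X,P_Q)\longrightarrow(P_Q)_x/\fb^h(P_Q)_x
\]
is surjective. On the other hand, $\fb^h\subset\fj_{sh}\subset\fj_{nQ}$. By \eqref{eq:root} with $t=1$, the map $\varphi_Q$ induces a map
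\[
F_{Q*}\big((P_Q)_x/\fb^h(P_Q)_x\big)\longrightarrow P\otimes k(x).
\]
It is surjective because $\varphi_Q$ is surjective at $x$. So there is a $g\in H^0(X,P_Q)$ such that $\varphi_Q(g)\in H^0(X,P)$ does not vanish at $x$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:local}]
Put $s=2n^2(n+1)$, and for $0\leq i\leq n$ put
\[
\ell_i=i(n+1),\qquad t_i=s+(n-i)(n-1).
\]
Let $\fa_0=0$. For $1\leq i\leq n$, let $\fa_i\subset\fj_{t_i}$ be the base ideal of the space of sections $H^0(X,\fj_{t_i}\otimes\ell_iA)$. Each $\fa_i\otimes\ell_iA$ is globally generated. We have $\fa_i\subset\fa_{i+1}$, since $A$ is globally generated and $t_{i+1}\leq t_i$.

For $0\leq i<n$, we have $t_i=t_{i+1}+n-1$ and
\[
t_{i+1}+n-1\leq s+n(n-1)=2n^3+3n^2-n\leq4n^3.
\]
By \eqref{eq:degree}, we may therefore apply Lemma~\ref{lem:key} with $\fa=\fa_i$, $\ell=\ell_i$ and $t=t_{i+1}$. It shows that no positive-dimensional component through $x$ of the zero set of $\fa_i$ is contained in the zero set of $\fa_{i+1}$. By induction, the zero set of $\fa_i$ has dimension at most $n-i$ at $x$.

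Thus $x$ is an isolated zero of $\fa_n\subset\fj_s$. Since $n\ell_n/s=\frac12$, the theorem follows from \eqref{eq:B} and Lemma~\ref{lem:isolated} with $\fb=\fa_n$ and $\ell=\ell_n$.
\end{proof}

\section{Effective bounds for ample and adjoint divisors}\label{sec:global}

Theorem~\ref{thm:local} uses one globally generated line bundle to produce a less positive one. We now apply it at the point where global generation begins. Arguments with a minimal twist of this kind are familiar from the positivity of direct images; see \cite{PS14}. By Lemma~\ref{lem:classes}(c), Theorems~\ref{thm:ample} and~\ref{thm:adjoint} below contain Theorem~\ref{thm:intro-pairs}.

\begin{thm}\label{thm:ample}
Let $D$ be an $F$-pure class on $X$ and $L$ an ample line bundle. Suppose that $aL-D$ is nef for an integer $a\geq0$, and put $b=\max\{N_n,2a+2\}$. Then $mL$ is globally generated for $m\geq b$ and very ample for $m>(n+1)b+a$.
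\end{thm}

\begin{proof}
Let $m_0$ be the least positive integer such that $mL$ is globally generated for all $m\geq m_0$. Suppose that $m_0>b$, and put $A=m_0L$ and $P=(m_0-1)L$. For every positive-dimensional subvariety $Z$ we have $A^{\dim Z}\cdot Z\geq m_0>N_n$. Since $m_0>2a+2$, both
\[
A-D=(m_0-a)L+(aL-D)\quad\text{and}\quad P-D-\tfrac12A=\Big(\frac{m_0}{2}-1-a\Big)L+(aL-D)
\]
are ample. By Theorem~\ref{thm:local}, $P$ is globally generated, contradicting the choice of $m_0$. Hence $m_0\leq b$. The second assertion follows from Lemma~\ref{lem:veryample}(b) with $A=bL$.
\end{proof}

\begin{cor}\label{cor:split}
Let $X$ be Frobenius split and $L$ ample. Then $mL$ is globally generated for $m\geq N_n$ and very ample for $m>(n+1)N_n$. If $X$ is Gorenstein, then $K_X+mL$ is globally generated for $m>nN_n$ and very ample for $m>(n+1)N_n$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:classes}(a), we may apply Theorem~\ref{thm:ample} with $D=0$ and $a=0$. As $N_n\geq4$, this gives the first assertion. If $X$ is Gorenstein, then $K_X$ is also an $F$-pure class, by Lemma~\ref{lem:classes}(b). The second assertion follows from Lemma~\ref{lem:veryample} with $D=K_X$ and $A=N_nL$.
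\end{proof}

Without an upper bound for $D$, we still have a bound for adjoint bundles that contain $D$ at least twice.

\begin{thm}\label{thm:adjoint}
Let $D$ be an $F$-pure class on $X$ and $L$ an ample line bundle. Let $r\geq2$ be an integer and $G$ a line bundle with $G=rD$ in $\Pic(X)\otimes\QQ$. Then for $m\geq r(N_n+2)$, the line bundle $G+mL$ is globally generated and $(n+2)(G+mL)$ is very ample.
\end{thm}

\begin{proof}
Write $N=N_n$. Let $m_0$ be the least nonnegative integer such that $G+mL$ is globally generated for all $m\geq m_0$. Suppose that $m_0\geq r(N+2)$, and put
\[
A=G+(m_0+N+1)L,\qquad P=G+(m_0-1)L=A-(N+2)L.
\]
Then $A$ is globally generated and $A-(N+1)L$ is nef. So $A$ is ample and satisfies \eqref{eq:degree} at every point. Since $rD=A-(m_0+N+1)L$, we have
\begin{align*}
A-D&=\Big(1-\frac1r\Big)A+\frac{m_0+N+1}{r}L,\\
P-D-\tfrac12A&=\Big(\frac12-\frac1r\Big)A+\Big(\frac{m_0+N+1}{r}-N-2\Big)L.
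\end{align*}
Both classes are ample. By Theorem~\ref{thm:local}, $P$ is globally generated, which is a contradiction. Hence $m_0<r(N+2)$.

Now let $m\geq r(N+2)$ and $A'=G+mL$. Then $A'$ is globally generated, and it is ample because $m>m_0$. The class $A'-D=(1-\frac1r)A'+\frac mrL$ is ample as well. So $(n+2)A'$ is very ample by Lemma~\ref{lem:veryample}(b).
\end{proof}

\begin{rem}
Dividing by $r$, we see that $K_X+\Delta+(N_n+2)L$ is nef in the setting of Theorem~\ref{thm:intro-pairs}, whatever the Cartier index of $K_X+\Delta$ may be.
\end{rem}

\begin{eg}
The bound in Theorem~\ref{thm:ample} must grow at least linearly with $a$. Indeed, let $L=\cO_C(w)$ for a Weierstrass point $w$ on a hyperelliptic curve $C$ of genus $g$. Then $K_C=aL$ with $a=2g-2$, and $(a+1)L=K_C+w$ has a base point. In Theorem~\ref{thm:adjoint}, the hypothesis $r\geq2$ cannot be removed, even for smooth surfaces, by \cite{GZZ22}.
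\end{eg}

\begin{question}
Can $N_n$ be replaced by a polynomial in $n$? Does Fujita's conjecture hold with its original constants for smooth Frobenius split varieties?
\end{question}

\section{Section rings and boundedness}\label{sec:applications}

We end with three consequences of these bounds.

\begin{cor}\label{cor:ring}
Let $X$ be Frobenius split and $L$ ample. Then $\bigoplus_{m\geq0}H^0(X,mL)$ is generated as a $k$-algebra in degrees at most $(n+1)N_n$.
\end{cor}

\begin{proof}
By Corollary~\ref{cor:split}, $A=N_nL$ is globally generated. Let $\pi\colon X\to\PP^n$ be an $A$-projection. Ample line bundles on $X$ have no higher cohomology \cite{MR85}, so $\pi_*(mL)$ satisfies the hypothesis of Theorem~\ref{thm:mumford} for $m>nN_n$. For these $m$, the multiplication map $H^0(X,mL)\otimes H^0(X,N_nL)\to H^0(X,(m+N_n)L)$ is therefore surjective. The claim follows by induction on the degree.
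\end{proof}

\begin{cor}\label{cor:canonical}
Let $(X,\Delta)$ be a sharply $F$-pure projective pair of dimension $n$. Suppose that $L=r(K_X+\Delta)$ is an ample Cartier divisor, where $r$ is a positive or negative integer. Then $(n+2)N_nL$ is very ample.
\end{cor}

\begin{proof}
The class $L-(K_X+\Delta)=(1-\frac1r)L$ is nef. Apply Theorem~\ref{thm:ample} with $a=1$, so that $b=N_n$.
\end{proof}

\begin{cor}\label{cor:bounded}
Fix positive integers $n$ and $v$, and put $m=(n+2)N_n$. Consider all polarized varieties $(X,L)$ of dimension $n$ with $L^n\leq v$, over algebraically closed fields of all positive characteristics, such that one of the following holds:
\begin{enumerate}
\item $X$ is Frobenius split;
\item there is a sharply $F$-pure pair $(X,\Delta)$ such that $L-(K_X+\Delta)$ is $\QQ$-Cartier and nef.
\end{enumerate}
Then all the pairs $(X,mL)$ occur as geometric fibers of one polarized projective family over a scheme of finite type over $\ZZ$.
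\end{cor}

\begin{proof}
By Lemma~\ref{lem:classes} and Theorem~\ref{thm:ample}, the line bundle $mL$ is very ample. It embeds $X$ as a nondegenerate subvariety of degree at most $m^nv$, in a projective space whose dimension is therefore less than $m^nv+n$. The subvarieties of bounded degree in the geometric fibers of a fixed projective space over $\ZZ$ form a bounded family \cite[Corollaire~6.11]{Kle71}.
\end{proof}

\end{document}
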